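\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title[The square lattice RVB state]{The square lattice RVB state is a critical spin liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nearest-neighbour resonating valence bond (RVB) state is the equal superposition of all coverings of a lattice by spin-$1/2$ singlets. On the square lattice, heuristics and simulations have long indicated that it is a spin liquid with critical correlations.

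We prove this. The states on even tori converge, and all truncated correlations of local observables decay at least like a power of the distance, uniformly in the volume. Hence there is no valence bond solid order, and no long-range order of any other local observable. On the other hand, some of these correlations do not decay faster than a power.
\end{abstract}

\maketitle

\section*{Introduction}

Anderson~\cite{And1,And2} proposed that a quantum antiferromagnet may avoid every kind of order by resonating between many pairings of its spins into singlets. The simplest wave function of this type is
\[
\Psi=\sum_{D}\ \bigotimes_{e\in D}\ (\text{singlet on } e),
\]
where $D$ runs over the perfect matchings of the square lattice. It has been studied since the work of Sutherland~\cite{Sut} and of Liang, Dou\c{c}ot and Anderson~\cite{LDA}, and it is an exact ground state of finite-range $SU(2)$-invariant Hamiltonians~\cite{CF}.

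Whether $\Psi$ is really a liquid is not clear from its definition. The summands are not orthogonal, and their overlaps induce an attraction between parallel dimers~\cite{DDR}. A strong attraction of this kind produces a columnar crystal~\cite{HP}. A weak one is known to leave the dimer model critical~\cite{GMT}, but $\Psi$ contains no small parameter. On the cubic lattice the same wave function is found numerically to be magnetically ordered~\cite{AAM}. On the square lattice, the simulations of Albuquerque and Alet~\cite{AA} and of Tang, Sandvik and Henley~\cite{TSH} show short-ranged two-spin correlations, and four-spin correlations which decay like $|x|^{-1.2}$. The rigorous results concern the linear independence of the summands~\cite{CCK,WS}. As far as we know, both the existence of the infinite-volume state and the absence of crystalline order have remained open.

In this article we settle these questions. Let $\langle\cdot\rangle_L$ be the expectation in the state $\Psi$ on the torus of even side $L$, and let $\tau_x$ be the translation by $x$. We show that
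\begin{itemize}
\item there is an absolute constant $c>0$ such that for all local observables $A$ and $B$,
\[
|\langle A\,\tau_xB\rangle_L-\langle A\rangle_L\langle B\rangle_L|\leq C_{A,B}|x|^{-c}
\]
uniformly in $L$, and $\langle\cdot\rangle_L$ converges to a state $\langle\cdot\rangle$ on $\Z^2$ (Theorem~\ref{thm:main}). In particular, N\'eel, columnar, plaquette, staggered and nematic order are all absent;
\item there are $SU(2)$-invariant local observables $A$ and $B$ for which
\[
\sum_{n\geq1} n\,|\langle A\,\tau_{(n,n)}B\rangle-\langle A\rangle\langle B\rangle|=\infty
\]
(Theorem~\ref{thm:critical}), so that the correlation length is infinite.
\end{itemize}
The second result uses a local linear independence property which Wildeboer and Seidel~\cite{WS} established by an exact computer calculation. The first does not. We do not identify the true exponents, and we do not prove the exponential decay expected for the two-spin function.

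The proof introduces defects with a small weight $m$, and compares two models with defects. One is a double dimer model with holes. It is reflection positive, and we show that its holes have density $o(m)$. The other consists of free fermions which are only partially projected onto single occupancy. It is negatively associated, and we show that its response to conditioning is bounded by $1/m$ times the density of defects. Together the two bounds say that the response is small, and an entropy argument carries this over to $m=0$.

We note that the fermionic form of $\Psi$ goes back to Read and Chakraborty~\cite{RC}, and that the use of defects follows the theory of Heilmann and Lieb~\cite{HL}. Closest to our second step is the recent preprint~\cite{Gut}, which obtains zero-free sectors and covariance bounds for partially projected free fermions, with constants that degenerate as the weight of the defects tends to zero. Our first step is a Mermin--Wagner theorem. For monomers in the ordinary dimer model and related models, such a theorem was proved by Taggi and Wu~\cite{TW}. Our argument adapts those of McBryan and Spencer~\cite{MS} and of Koma and Tasaki~\cite{KT}.

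The sections are arranged as follows:
\begin{itemize}
\item In Sect.~\ref{sec:model} we define the state and two associated probability measures.
\item In Sect.~\ref{sec:holes} we prove Gaussian domination for the dimer flux, and deduce the bound on the density of holes.
\item In Sect.~\ref{sec:fermions} we compare the state with partially projected fermions.
\item In Sect.~\ref{sec:NA} we use negative association to show that the fermionic model is insensitive to perturbations of small entropy.
\item In Sect.~\ref{sec:Z2} we prove the two theorems.
\end{itemize}

\section{The model}\label{sec:model}

Throughout, $L\geq 8$ is even, $\T_L=(\Z/L\Z)^2$, and $|x|$ is the distance from $x$ to the origin in the supremum norm. We identify a set of vertices with the subgraph that it induces. We put $\varepsilon(x)=(-1)^{x_1+x_2}$, and call $x$ \emph{even} or \emph{odd} accordingly. The number of perfect matchings of $G$ is denoted by $M(G)$, with $M(\emptyset)=1$.

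\subsection{The RVB state}
Each vertex carries a copy of $\mathbb C^2$ with basis $\uparrow,\downarrow$. For an edge $e$, let $s_e={\uparrow\otimes\downarrow}-{\downarrow\otimes\uparrow}$ be the singlet on its endpoints, the even one being written first. For $G\subseteq\T_L$ we define
\[
|D\rangle=\bigotimes_{e\in D}s_e,\qquad \Psi_G=\sum_D|D\rangle,\qquad Z(G)=\|\Psi_G\|^2,
\]
where $D$ runs over the perfect matchings of $G$. A \emph{local observable} is an operator acting on finitely many spins of $\Z^2$. For $L$ large enough to contain its support, we set
\[
\langle A\rangle_L=\frac{\langle\Psi_{\T_L},A\Psi_{\T_L}\rangle}{Z(\T_L)}.
\]
This state is $SU(2)$-invariant. It is also invariant under the translations, rotations and reflections of the torus, since exchanging the two sublattices reverses the sign of an even number of singlets.

\subsection{Double dimers with holes}
A configuration of this model on $G$ consists of a set $H\subseteq G$ of \emph{holes}, a colouring of $G\setminus H$ with the colours $1$ and $2$, and two perfect matchings $D,D'$ of $G\setminus H$ which use only monochromatic edges. Its weight is $m^{|H|}$, where $m\in[0,1]$.

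If the colours label the basis $(\uparrow,\downarrow)$ at even vertices and $(\downarrow,-{\uparrow})$ at odd ones, then $s_e=|1,1\rangle+|2,2\rangle$. Hence $\langle D'|D\rangle$ is the number of colourings compatible with $D$ and $D'$, and the partition function is
\begin{align}\label{eq:Zplus}
Z^+_m(G)=\sum_{\substack{V_1,V_2\subseteq G\\ V_1\cap V_2=\emptyset}}m^{|G\setminus(V_1\cup V_2)|}M(V_1)^2M(V_2)^2=\sum_{H\subseteq G}m^{|H|}Z(G\setminus H).
\end{align}
We write $\bP_m$ for the probability measure on $\T_L$. For $m=0$ this is the loop gas of~\cite{Sut}.

Give each edge a \emph{label} in $\{0,1,2\}^2$. The first coordinate is the colour of the edge if it belongs to $D$ and is $0$ otherwise, and the second is defined in the same way from $D'$. The weight of a labelling is a product over the vertices. A vertex has weight $m$ if its four labels vanish, weight $1$ if it meets exactly one edge of $D$ and one of $D'$ and these have the same colour, and weight $0$ otherwise. In particular $1\leq Z_m^+(\T_L)\leq 81^{L^2}$, and
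\[
\lambda_L:=Z(\T_L)^{1/L^2}\in[1,81].
\]

Let $\theta$ be the reflection in two antipodal horizontal or vertical lines which bisect edges. Given the labels of the bisected edges, the two halves of the torus are independent, and their laws are mirror images. Hence $\bP_m$ is reflection positive, and for events $\mathcal A$ and $\mathcal B$ which depend on opposite halves,
\begin{align}\label{eq:RP}
\bP_m(\mathcal A\cap\mathcal B)^2\leq\bP_m(\mathcal A\cap\theta\mathcal A)\,\bP_m(\mathcal B\cap\theta\mathcal B).
\end{align}
The chessboard estimate~\cite{FILS}, applied to the unit squares centred at the vertices, gives
\begin{align}\label{eq:chess}
\bP_m(S\subseteq H)\leq\bP_m(H=\T_L)^{|S|/L^2}=m^{|S|}Z^+_m(\T_L)^{-|S|/L^2}\leq m^{|S|}
\end{align}
for all $S\subseteq\T_L$. The left-hand side is at least $m^{|S|}Z(\T_L\setminus S)/Z^+_m(\T_L)$. Letting $m\to0$ we obtain
\begin{align}\label{eq:remove}
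Z(\T_L\setminus S)\leq\lambda_L^{-|S|}Z(\T_L).
\end{align}

\subsection{Measured spins}\label{sec:measured}
To treat all observables at once, we measure the spins in random directions, as in~\cite{HKP}. Let $(\alpha_x)_{x\in\T_L}$ be independent and uniform in $\{1,2,3\}$, and let $u_{x,\pm}$ be unit eigenvectors, with eigenvalues $\pm1$, of the Pauli matrix with index $\alpha_x$. For $\sigma\in\{\pm1\}^G$, put
\[
\psi^\alpha_G(\sigma)=\Big\langle\bigotimes_{x\in G}u_{x,\sigma_x},\Psi_G\Big\rangle .
\]
Given $\alpha$, sample $\sigma\in\{\pm1\}^{\T_L}$ with probability $|\psi^\alpha_{\T_L}(\sigma)|^2/Z(\T_L)$. We denote by $\bQ$ the law of $\eta=(\alpha,\sigma)$, and also the corresponding expectation. It is translation invariant and has the following two properties.
\begin{enumerate}
\item[(i)] If $A$ is a product of Pauli matrices with indices $a_x$ over the vertices $x$ of a set $Y$, then $\langle A\rangle_L=\bQ[f_A]$, where $f_A(\eta)=\prod_{x\in Y}3\sigma_x\one\{\alpha_x=a_x\}$. Such products span all local observables, and $f_{AB}=f_Af_B$ if the supports are disjoint.
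\item[(ii)] For every $\Lambda\subseteq\T_L$, the restrictions $\alpha_\Lambda$ and $\eta_{\Lambda^c}$ are independent. Indeed, the sum over $\sigma_\Lambda$ is a partial trace, which does not depend on the basis.
\end{enumerate}

\section{Gaussian domination and the density of holes}\label{sec:holes}

We divide $\T_L$ into \emph{cells} $\{2u_1,2u_1+1\}\times\{2u_2,2u_2+1\}$, indexed by $u\in\T_{L/2}$. Two adjacent cells $u,v$ are joined by two edges, and the \emph{flux} from $u$ to $v$ is
\[
J(u,v)=\sum_{x\in u,\,y\in v}\varepsilon(x)\one\{xy\in D\}=-J(v,u).
\]
Every vertex which is not a hole meets one edge of $D$, and the edges inside a cell join vertices of opposite parity. Therefore
\begin{align}\label{eq:div}
\sum_{v\sim u}J(u,v)=-\sum_{x\in u\cap H}\varepsilon(x).
\end{align}

\begin{lemma}[Gaussian domination]\label{lem:GD}
Let $m\in[0,1]$, $e\in\{\pm e_1,\pm e_2\}$ and $f:\T_{L/2}\to[-1,1]$. Then
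\[
\bE_m\exp\Big(\sum_uf(u)J(u,u+e)\Big)\leq\exp\Big(2\sum_uf(u)^2\Big).
\]
\end{lemma}

\begin{proof}
By symmetry we can take $e=e_2$. Let $t$ and $t'$ be labellings of the horizontal edges to the left and to the right of a column. Let $T(t,t')$ be the product of the vertex weights in the column, summed over the labels of its vertical edges. The matrix $T$ is real and symmetric, and $Z^+_m(\T_L)=\Tr T^L$.

Let $F_j$ be the operator which acts on the first coordinates of the labels in rows $2j+1$ and $2j+2$ by
\[
F_j|0,0\rangle=|1,1\rangle+|2,2\rangle,
\]
and which annihilates the other eight basis vectors. The weight of a vertex does not depend on the direction in which its edge of $D$ leaves it. A vertical edge of $D$ can therefore be traded for two horizontal half-edges of the same colour pointing to the right. It follows that for any set $\mathcal J$ of indices, $T\prod_{j\in\mathcal J}F_j$ is the transfer matrix of a column in which the edges between rows $2j+1$ and $2j+2$, $j\in\mathcal J$, are required to lie in $D$. By left-right symmetry, this matrix also equals $(\prod_{j\in\mathcal J}F_j^{\top})T$.

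For $u=(i,j)$, the flux $J(u,u+e_2)$ is the indicator of such an edge in column $2i+1$ minus the indicator of the one in column $2i$. Hence
\[
Z_m^+(\T_L)\,\bE_m\exp\Big(\sum_uf(u)J(u,u+e_2)\Big)=\Tr\prod_{i=0}^{L/2-1}TX_iT,
\]
where
\[
X_i=\prod_j\big(1+(e^{-f(i,j)}-1)F_j\big)\big(1+(e^{f(i,j)}-1)F_j^{\top}\big).
\]
By H\"older's inequality for Schatten norms, the trace is at most $\Tr T^L\prod_i\|X_i\|$.

It remains to bound the norm of one factor of $X_i$. Write $g=e^{-f}-1$, $g'=e^f-1$ and $w=2\cosh f-2$, so that $g+g'=w=-gg'$. In the orthonormal pair $|0,0\rangle$, $(|1,1\rangle+|2,2\rangle)/\sqrt2$ the factor has the matrix
\[
\begin{pmatrix}1&\sqrt2g'\\ \sqrt2g&1+2gg'\end{pmatrix},
\]
and it is the identity on the orthogonal complement. This matrix has determinant one, and the squares of its entries sum to $2+6w^2$. Its singular values are thus $e^{\pm\vartheta}$, with $\vartheta\leq\sinh\vartheta=\sqrt{3/2}\,w\leq2f^2$.
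\end{proof}

From now on we set $\gamma=1/768$. The next result improves on the bound $\bP_m(0\in H)\leq m$ from~\eqref{eq:chess}.

\begin{proposition}\label{prop:MW}
Let $r\geq2$ be an integer, $L\geq8r$ and $m\leq r^{-3}$. Then
\[
\bP_m(0\in H)\leq20\,mr^{-\gamma}.
\]
\end{proposition}

\begin{proof}
For a cell $u$, let $\varphi(u)=\log(r/\max\{|u|,1\})$ if $|u|\leq r$, and $\varphi(u)=0$ otherwise. By~\eqref{eq:div} and summation by parts,
\[
\sum_u\varphi(u)\sum_{x\in u\cap H}\varepsilon(x)=\sum_{\{u,v\}:\,u\sim v}(\varphi(v)-\varphi(u))J(u,v)=\sum_{e\in\{\pm e_1,\pm e_2\}}Y_e,
\]
where
\[
Y_e=-\sum_{k=1}^{r-1}\log(1+\tfrac1k)\sum_{u:\ u\cdot e=|u|=k}J(u,u+e).
\]
The squares of the coefficients in $Y_e$ sum to $\sum_{k<r}(2k+1)\log^2(1+\frac1k)\leq3\log r$. Applying Lemma~\ref{lem:GD} to $Y_e/48$, we find that the event $\mathcal B_e=\{Y_e\geq\frac14\log r\}$ satisfies
\[
\bP_m(\mathcal B_e)\leq r^{-1/192}\,r^{6/48^2}=r^{-2\gamma}.
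\]
Let $\theta$ be the reflection which exchanges the cells $0$ and $e$. The events $\{0\in H\}$ and $\mathcal B_e$ depend on opposite halves of the torus. By~\eqref{eq:RP} and~\eqref{eq:chess}, their intersection has probability at most $mr^{-\gamma}$.

The cells in the support of $\varphi$ contain at most $16r^2$ vertices. If the origin is the only hole among them, then $\sum_eY_e=\log r$, and one of the four events $\mathcal B_e$ occurs. Using~\eqref{eq:chess} for the case of a second hole, we get
\[
\bP_m(0\in H)\leq4mr^{-\gamma}+16r^2m^2\leq20\,mr^{-\gamma}.\qedhere
\]
\end{proof}

For even $R$, let $\Lambda_R=\{0,\ldots,R-1\}^2$.

\begin{corollary}\label{cor:box}
If in addition $L\geq R^2$, then
\[
Z^+_m(\Lambda_R)\leq81^{4R+4}\,\lambda_L^{R^2}\exp(20\,mr^{-\gamma}R^2).
\]
\end{corollary}

\begin{proof}
Let $a(m)=Z^+_m(\T_L)^{1/L^2}\in[1,81]$. Since $(\log a)'(m)=\bP_m(0\in H)/m$ and $a(0)=\lambda_L$, the proposition gives $a(m)\leq\lambda_L\exp(20mr^{-\gamma})$. The torus contains $\lfloor L/R\rfloor^2$ disjoint translates of $\Lambda_R$ whose complement is a union of cells, and hence has a perfect matching. So $Z^+_m(\Lambda_R)^{\lfloor L/R\rfloor^2}\leq a(m)^{L^2}$. As $L/\lfloor L/R\rfloor\leq R+2$, we conclude that $Z_m^+(\Lambda_R)\leq a(m)^{(R+2)^2}$.
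\end{proof}

\section{Relationship with free fermions}\label{sec:fermions}

In this section and the next, $\Lambda=\Lambda_R$ and $m\in(0,1]$. We write $\Lambda^\circ=\{1,\ldots,R-2\}^2$ and $\partial\Lambda=\Lambda\setminus\Lambda^\circ$.

\subsection{Partially projected fermions}
Each vertex $x\in\Lambda$ carries two \emph{modes} $(x,+)$ and $(x,-)$. Let $\bK$ be a complex matrix whose rows are indexed by the modes of the even vertices, and whose columns are indexed by the modes of the odd ones. For a set of modes $\omega$, let $I$ be the set of rows which belong to $\omega$, and $I'$ the set of columns which do \emph{not} belong to $\omega$. Note that $|I|=|I'|$ if and only if $|\omega|=|\Lambda|$. In this case we define
\[
\pi(\omega)=|\det\bK[I,I']|^2,
\]
the empty determinant being one. Otherwise we put $\pi(\omega)=0$. By the Cauchy--Binet formula,
\begin{align}\label{eq:CB}
\sum_\omega\pi(\omega)\prod_{p\in\omega}z_p=\det\big(\mathbf z_{\mathrm{odd}}+\bK^*\mathbf z_{\mathrm{even}}\bK\big),
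\end{align}
where $\mathbf z_{\mathrm{even}}$ and $\mathbf z_{\mathrm{odd}}$ are the diagonal matrices of the variables $z_p$.

Let $n_x\in\{0,1,2\}$ be the number of modes of $x$ in $\omega$. We call $x$ a \emph{defect} if $n_x\neq1$, we write $d(\omega)$ for the number of defects, and we consider the probability measure
\[
\mu_m(\omega)=\frac1{Z_m}m^{d(\omega)}\pi(\omega).
\]
We identify a spin $\sigma_x$ with the state of $x$ in which the only occupied mode is $(x,\varepsilon(x)\sigma_x)$. It selects the row or the column $(x,\sigma_x)$.

Let $K(a,b)$ be $1$ if $ab$ is a horizontal edge, $\mathrm i$ if it is a vertical edge, and $0$ otherwise. The matrices of interest to us are
\[
\bK^\alpha\big((a,\sigma),(b,\sigma')\big)=K(a,b)\,\langle u_{a,\sigma}\otimes u_{b,\sigma'},s_{ab}\rangle,
\]
and we denote the associated measure by $\mu^\alpha_m$. The scalar products above form a $2\times2$ matrix $U_aU_b$, where $U_a$ and $U_b$ are unitary and depend only on $\alpha_a$ and $\alpha_b$ respectively.

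\begin{lemma}\label{lem:doublons}
The partition function $Z_m$ of $\mu_m^\alpha$ does not depend on $\alpha$, and for $m\leq1/17$,
\[
Z_m\leq(1+16m^2)^{2R^2}Z^+_{17m}(\Lambda).
\]
\end{lemma}

\begin{proof}
The number $Z_m$ is determined by the polynomial~\eqref{eq:CB} with $z_{(x,+)}=z_{(x,-)}$ for all $x$. This polynomial is unaffected by the unitaries $U_x$, so we can replace $\bK^\alpha$ by $K\otimes\mathrm{Id}$. Each minor of this matrix is a product of two minors of $K$, or is zero. Therefore
\[
Z_m\leq\sum_{V_1,V_2\subseteq\Lambda}m^{|V_1\cap V_2|+|\Lambda\setminus(V_1\cup V_2)|}M(V_1)^2M(V_2)^2 .
\]
Split a perfect matching of $V_2$ into the set $\Gamma$ of its edges which meet $V_1$, and a perfect matching of $V_2'=V_2\setminus V(\Gamma)$, where $V(\Gamma)$ is the set of endpoints of $\Gamma$. There are at most $4^{|V_1\cap V_2|}$ choices of $\Gamma$, and hence $M(V_2)^2\leq4^{|V_1\cap V_2|}\sum_\Gamma M(V_2')^2$. The set $V_2'$ is disjoint from $V_1$. With $H=\Lambda\setminus(V_1\cup V_2')$, we get
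\[
Z_m\leq\sum_{V_1\cap V_2'=\emptyset}M(V_1)^2M(V_2')^2\sum_\Gamma(4m)^{|V(\Gamma)\cap V_1|}m^{|H\setminus V(\Gamma)|},
\]
where $\Gamma$ now runs over the matchings in $V_1\cup H$ all of whose edges meet $V_1$. In the inner sum, an edge inside $V_1$ is absent or contributes $16m^2$, and there are at most $2R^2$ such edges. A vertex of $H$ is unmatched and contributes $m$, or is matched in one of at most four ways and contributes $4m$. The inner sum is thus at most $(1+16m^2)^{2R^2}(17m)^{|H|}$, and we conclude by~\eqref{eq:Zplus}.
\end{proof}

\subsection{Comparison with the torus}

\begin{proposition}\label{prop:domination}
Let $L\geq R+2$. For every $\alpha$ there is a probability measure $\nu$ on $\{\pm1\}^{\Lambda^c}$ such that
\[
\bQ(\sigma_{\Lambda^\circ},\sigma_{\Lambda^c}\mid\alpha)\leq\Theta\,\mu^\alpha_m(\sigma_{\Lambda^\circ})\,\nu(\sigma_{\Lambda^c}),\qquad\text{where}\quad\Theta=2^{16R}m^{-4R}\lambda_L^{-R^2}Z_m .
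\]
\end{proposition}

\begin{proof}
Let $S\subseteq\partial\Lambda$, and let $\sigma$ be a spin configuration on $\Lambda\setminus S$. Let $\omega$ be the set of modes which selects exactly the rows and columns $(x,\sigma_x)$, $x\in\Lambda\setminus S$. Its set of defects is $S$, and we claim that
\begin{align}\label{eq:Kasteleyn}
\pi(\omega)=|\psi^\alpha_{\Lambda\setminus S}(\sigma)|^2.
\end{align}
Indeed, a cycle formed by two perfect matchings of $\Lambda\setminus S$ surrounds no vertex of $S$, and so it surrounds an even number of vertices of $\Z^2$. By Kasteleyn's argument~\cite{Kas,Ken}, the sign of the permutation times the product of the entries of $K$ is then the same for all perfect matchings of $\Lambda\setminus S$. Expanding the determinant gives~\eqref{eq:Kasteleyn}.

We now sort the perfect matchings of $\T_L$ by the set $\Gamma$ of their edges between $\Lambda$ and $\Lambda^c$. There are at most $2^{4R}$ such sets. Write $S=V(\Gamma)\cap\Lambda$ and $S'=V(\Gamma)\setminus\Lambda$, so that $|S|=|S'|\leq4R$. The singlets on $\Gamma$ contribute to the amplitude entries of unitary matrices, which have modulus at most one. By the Cauchy--Schwarz inequality,
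\[
|\psi^\alpha_{\T_L}(\sigma)|^2\leq2^{4R}\sum_\Gamma|\psi^\alpha_{\Lambda\setminus S}(\sigma)|^2\,|\psi^\alpha_{\Lambda^c\setminus S'}(\sigma)|^2,
\]
where each amplitude is evaluated at the appropriate restriction of $\sigma$. By~\eqref{eq:Kasteleyn},
\[
\sum_{\sigma_{\partial\Lambda}}|\psi^\alpha_{\Lambda\setminus S}(\sigma)|^2\leq2^{|S|}m^{-|S|}Z_m\,\mu^\alpha_m(\sigma_{\Lambda^\circ})\leq2^{4R}m^{-4R}Z_m\,\mu^\alpha_m(\sigma_{\Lambda^\circ}),
\]
and by~\eqref{eq:remove},
\[
\sum_{\sigma_{\Lambda^c}}\sum_\Gamma|\psi^\alpha_{\Lambda^c\setminus S'}(\sigma)|^2=\sum_\Gamma2^{|S'|}Z(\Lambda^c\setminus S')\leq2^{8R}\lambda_L^{-R^2}Z(\T_L).
\]
It remains to take $\nu$ proportional to $\sum_\Gamma|\psi^\alpha_{\Lambda^c\setminus S'}|^2$.
\end{proof}

\section{Negative association}\label{sec:NA}

The results of this section hold for an arbitrary matrix $\bK$, and we write $\mu=\mu_m$.

We first recall what we need from the work of Borcea, Br\"and\'en and Liggett~\cite{BBL}. A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. A nonzero polynomial $\det(\sum_pz_pA_p)$ with positive semidefinite $A_p$ is stable, and~\eqref{eq:CB} is of this form. Each of the following operations turns a stable polynomial into a stable or zero one:
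\begin{itemize}
\item multiplying a variable by a positive constant, or identifying two variables;
\item differentiating, or setting a variable to zero;
\item \emph{polarization}, which for a variable $t$ of degree at most two replaces $a_0+a_1t+a_2t^2$ by $a_0+a_1(t'+t'')/2+a_2t't''$.
\end{itemize}
A random subset $\omega$ of a finite set whose generating polynomial is stable is \emph{negatively associated}~\cite[Theorem~4.9]{BBL}. In particular, the law of $\omega\setminus\{p\}$ given $p\in\omega$ is stochastically dominated by its law given $p\notin\omega$.

\subsection{Monotonicity}
The measure $\mu$ itself need not be negatively associated. The property is restored if at every vertex we either forget which mode is occupied, or remove the weight $m$. For $O\subseteq\Lambda$, let $\mu^O$ be defined like $\mu$, except that the defects in $O$ have weight one. Conditioned on the state of a vertex, this measure does not depend on whether that vertex belongs to $O$.

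\begin{lemma}\label{lem:monotone}
Condition $\mu^O$ on the states of some modes of $O$. Let $p$ be another mode of $O$, both states of which have positive conditional probability. Consider the vector formed by the indicators of the remaining modes of $O$ and the numbers $n_x$, $x\notin O$. Its law given $p\in\omega$ is stochastically dominated by its law given $p\notin\omega$.
\end{lemma}

\begin{proof}
Start from~\eqref{eq:CB} and treat the vertices $x\notin O$ one by one. Identifying the two variables of $x$ gives a stable polynomial $a_0+a_1t+a_2t^2$. Polarize it, and put $t'=\kappa t$ and $t''=t/\kappa$, where $\kappa>0$ solves $\kappa+\kappa^{-1}=2/m$. This shows that $ma_0+a_1t+ma_2t^2$ is stable. Polarize once more. We end with the stable generating polynomial of a random set in which the modes of $O$ and the numbers $n_x$, $x\notin O$, have the same joint law as under $\mu^O$. Conditioning on a mode amounts to differentiating or setting a variable to zero, so negative association applies.
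\end{proof}

\subsection{The effect of conditioning}
Let $\|\cdot\|_X$ denote the total variation distance between the marginals on the modes of $X\subseteq\Lambda$. Let $\Delta$ be the expected number of defects under $\mu$. We fix disjoint nonempty sets $X_1,\ldots,X_n\subseteq\Lambda$, each with at most $b\leq|\Lambda|/4$ vertices.

\begin{proposition}\label{prop:pinning}
Let $\xi$ be a configuration of the modes of a set $S\subseteq\Lambda$ with $\mu(\xi)>0$. Then
\[
\sum_{i=1}^n\|\mu(\,\cdot\mid\xi)-\mu\|_{X_i}\leq\frac{17(\Delta+|S|)}m .
\]
\end{proposition}

\begin{proof}
The bound is trivial if $|S|>|\Lambda|/4$, so assume the contrary. Both sides are continuous in $\bK$, and hence we can also assume that no minor of $\bK$ vanishes. Then every set of $|\Lambda|$ modes has positive weight, and every configuration on at most $|\Lambda|/2$ vertices has positive probability. We write $\mu_\xi=\mu(\,\cdot\mid\xi)$, and $\mu_\emptyset$ when all modes of $S$ are empty.

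{\bf Step I: the number of defects.} Add one mode to $\xi$. By Lemma~\ref{lem:monotone} with $O=S$, the vector $(n_x)_{x\notin S}$ decreases stochastically. Its sum decreases by exactly one, since $|\omega|=|\Lambda|$. In a monotone coupling only one coordinate changes, so the expected number of defects outside $S$ changes by at most one. Any two configurations on $S$ differ in at most $2|S|$ modes, and $\mu$ is a mixture of the measures $\mu_{\xi'}$. Therefore, for every $\xi$,
\begin{align}\label{eq:count}
\sum_{x\notin S}\mu_\xi(n_x\neq1)\leq\Delta+2|S|.
\end{align}

{\bf Step II: one vertex.} Let $x\notin S$, and let $\zeta$ be a configuration on a set $Y$ of fewer than $b$ vertices, disjoint from $S\cup\{x\}$. Let $\rho$ and $\rho'$ be the laws of the state of $x$ under $\mu_\emptyset(\,\cdot\mid\zeta)$ and $\mu_\xi(\,\cdot\mid\zeta)$, and let $\delta$ and $\delta'$ be their probabilities of a defect. Define $\tilde\rho,\tilde\rho',\tilde\delta,\tilde\delta'$ in the same way with $\mu^{\{x\}}$ in place of $\mu$.

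The law $\tilde\rho$ is obtained from $\rho$ by multiplying the weights of the two defect states by $1/m$ and normalizing. Hence
\[
\|\rho-\tilde\rho\|=\tilde\delta-\delta\leq\tilde\delta\leq\delta/m,
\]
and the same holds with primes. We now pass from the empty configuration on $S$ to $\xi$ one mode at a time, and apply Lemma~\ref{lem:monotone} with $O=S\cup Y\cup\{x\}$. It shows that $\tilde\rho$ stochastically dominates $\tilde\rho'$. In a monotone coupling the two states can differ only if the values of $n_x$ differ, and so
\[
\|\tilde\rho-\tilde\rho'\|\leq\tilde\rho[n_x-1]-\tilde\rho'[n_x-1]\leq\tilde\delta+\tilde\delta'.
\]
Altogether,
\begin{align}\label{eq:onesite}
\|\rho-\rho'\|\leq\tfrac2m(\delta+\delta').
\end{align}

{\bf Step III: conclusion.} Suppose that $X_i\cap S=\emptyset$. Couple $\mu_\emptyset$ and $\mu_\xi$ on $X_i$ one vertex at a time, using an optimal coupling of the conditional laws at each step. The probability that both samples equal $\zeta$ on the vertices revealed so far is at most $\min\{\mu_\emptyset(\zeta),\mu_\xi(\zeta)\}$. Multiplying~\eqref{eq:onesite} by this number and summing over $\zeta$ and over the steps gives
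\[
\|\mu_\xi-\mu_\emptyset\|_{X_i}\leq\frac2m\sum_{x\in X_i}\big(\mu_\emptyset(n_x\neq1)+\mu_\xi(n_x\neq1)\big).
\]
By~\eqref{eq:count}, the sum over all such $i$ is at most $4(\Delta+2|S|)/m$. Averaging over $\xi$, we get the same bound with $\mu$ in place of $\mu_\xi$. At most $|S|$ of the sets $X_i$ meet $S$. The triangle inequality thus bounds the sum in the statement by $8(\Delta+2|S|)/m+|S|$.
\end{proof}

\subsection{Perturbations of small entropy}
We next replace the conditioning by an arbitrary change of measure. This is done by revealing a few randomly chosen sets, in the spirit of the pinning argument of Montanari~\cite{Mon}.

\begin{corollary}\label{cor:entropy}
Let $\nu$ be a probability measure on the configurations of a set containing $X_1,\ldots,X_n$, and let $\Ent(\nu\,|\,\mu)$ be its relative entropy with respect to the marginal of $\mu$ on that set. Then for every integer $k\geq1$,
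\[
\frac1n\sum_{i=1}^n\|\nu-\mu\|_{X_i}\leq\sqrt{\frac{\Ent(\nu\,|\,\mu)}{2k}}+\frac{17(\Delta+kb)}{mn}.
\]
\end{corollary}

\begin{proof}
We can assume that the entropy is finite. Let $i_1,\ldots,i_k$ be independent and uniform in $\{1,\ldots,n\}$. Let $\xi_j$ be the restriction to $X_{i_1}\cup\cdots\cup X_{i_{j-1}}$ of an independent sample of $\nu$. By Pinsker's inequality and the chain rule for relative entropy,
\[
\sum_{j=1}^k2\,\bE\big\|\nu(\,\cdot\mid\xi_j)-\mu(\,\cdot\mid\xi_j)\big\|_{X_{i_j}}^2\leq\Ent(\nu\,|\,\mu).
\]
Choose $j$ for which the summand is smallest. Since $\nu=\bE[\nu(\,\cdot\mid\xi_j)]$, and $i_j$ is independent of $\xi_j$,
\[
\frac1n\sum_{i=1}^n\|\nu-\mu\|_{X_i}\leq\bE\big\|\nu(\,\cdot\mid\xi_j)-\mu(\,\cdot\mid\xi_j)\big\|_{X_{i_j}}+\bE\,\frac1n\sum_{i=1}^n\|\mu(\,\cdot\mid\xi_j)-\mu\|_{X_i}.
\]
We bound the first term by Jensen's inequality, and the second by Proposition~\ref{prop:pinning}.
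\end{proof}

\begin{remark}
For fixed $b$, the bound is useful when the entropy and $\Delta$ are both much smaller than $mn$. This is why the gain $r^{-\gamma}$ in Proposition~\ref{prop:MW} is needed.
\end{remark}

\section{The state on $\Z^2$}\label{sec:Z2}

\subsection*{Absence of long-range order}
We now combine the estimates of the previous three sections.

\begin{theorem}\label{thm:main}
Let $c=\gamma/32$. For all local observables $A$ and $B$ there is $C<\infty$ such that for all even $L$ large enough to contain their supports, and all $x\in\T_L\setminus\{0\}$,
\begin{align}\label{eq:cluster}
|\langle A\,\tau_xB\rangle_L-\langle A\rangle_L\langle B\rangle_L|\leq C|x|^{-c}.
\end{align}
Moreover, the limit $\langle A\rangle=\lim_{L\to\infty}\langle A\rangle_L$ exists, and $|\langle A\rangle_L-\langle A\rangle|\leq CL^{-c}$. The state $\langle\cdot\rangle$ is invariant under $SU(2)$ and all symmetries of $\Z^2$, and it satisfies~\eqref{eq:cluster}.
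\end{theorem}

\begin{proof}
By linearity we can assume that $A$ and $B$ are products of Pauli matrices, supported in a square $X$ with $b$ vertices. Let $f=f_A$ and $g=f_B$ be as in Sect.~\ref{sec:measured}. Below, $C$ denotes constants which depend only on $b$. Let $r$ be an integer which is large in terms of $b$, and set
\[
R=2r^4,\qquad m=\tfrac1{34}r^{-3},\qquad h=r^{-3-\gamma}R^2=4r^{5-\gamma}.
\]
We assume that $L\geq R^2$. Note that $m^2R^2$ and $R\log(1/m)$ are at most $Ch$.

By Lemma~\ref{lem:doublons} and Corollary~\ref{cor:box}, applied with $2m$ and $34m$ respectively,
\[
Z_m\leq Z_{2m}\leq\lambda_L^{R^2}e^{Ch}.
\]
Hence the constant of Proposition~\ref{prop:domination} satisfies $\log\Theta\leq Ch$. Summing the inequality in that proposition gives $\Theta\geq1$, and so $Z_m\geq\lambda_L^{R^2}e^{-Ch}$. By Jensen's inequality $2^\Delta\leq Z_{2m}/Z_m$, and therefore $\Delta\leq Ch$.

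Let $\hat\nu$ be the conditional law under $\bQ$ of $\sigma_{\Lambda^\circ}$ given $\alpha$ and $\sigma_{\Lambda^c}$. By Proposition~\ref{prop:domination} and the chain rule,
\[
\bQ\big[\Ent(\hat\nu\,|\,\mu^\alpha_m)\big]\leq\log\Theta\leq Ch.
\]
Choose $n\geq R^2/C$ disjoint translates $X_1,\ldots,X_n$ of $X$ in $\Lambda^\circ$, and apply Corollary~\ref{cor:entropy} with $k=\lceil r^{\gamma/2}h\rceil$. Since $h/(mn)\leq Cr^{-\gamma}$, we obtain
\begin{align}\label{eq:TV}
\bQ\Big[\frac1n\sum_{i=1}^n\|\hat\nu-\mu^\alpha_m\|_{X_i}\Big]\leq Cr^{-\gamma/4}.
\end{align}

Let $f_i$ be the translate of $f$ to $X_i$, extended by zero to configurations with a defect in $X_i$. Let $a_i$ be the average of $\mu^\alpha_m[f_i]$ over $\alpha_\Lambda$. This number does not depend on $L$. By property (ii) of Sect.~\ref{sec:measured},
\[
\bQ[f_i\mid\eta_{\Lambda^c}]-a_i=\bQ\big[\hat\nu[f_i]-\mu^\alpha_m[f_i]\ \big|\ \eta_{\Lambda^c}\big].
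\]
As $f$ is bounded, \eqref{eq:TV} yields
\[
\frac1n\sum_{i=1}^n\bQ\big|\bQ[f_i\mid\eta_{\Lambda^c}]-a_i\big|\leq Cr^{-\gamma/4}.
\]
We have $\bQ[f_i]=\langle A\rangle_L$ for all $i$, and it follows that
\begin{align}\label{eq:two}
\frac1n\sum_{i=1}^n|\langle A\rangle_L-a_i|\leq Cr^{-\gamma/4},\qquad\frac1n\sum_{i=1}^n\bQ\big|\bQ[f_i\mid\eta_{\Lambda^c}]-\bQ[f_i]\big|\leq Cr^{-\gamma/4}.
\end{align}

By the first inequality, the numbers $\langle A\rangle_L$ with $L\geq4r^8$ lie within $Cr^{-\gamma/4}$ of one another. This proves the convergence and its rate.

To prove~\eqref{eq:cluster} we can assume that $|x|$ is large. Take $r=\lfloor(|x|/4)^{1/8}\rfloor$, so that $L\geq|x|\geq R^2$. The translate $g_i$ of $g$ to $X_i+x$ is then a bounded function of $\eta_{\Lambda^c}$. By property (i) and translation invariance, for every $i$,
\[
|\langle A\,\tau_xB\rangle_L-\langle A\rangle_L\langle B\rangle_L|=|\operatorname{Cov}_{\bQ}(f_i,g_i)|\leq C\,\bQ\big|\bQ[f_i\mid\eta_{\Lambda^c}]-\bQ[f_i]\big|.
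\]
We average over $i$ and use the second inequality in~\eqref{eq:two}. The statements about $\langle\cdot\rangle$ follow by letting $L\to\infty$.
\end{proof}

\begin{corollary}
Let $A$ be a local observable, let $(w_x)_{x\in\T_L}$ be complex numbers of modulus at most one, and let $\bar A=L^{-2}\sum_xw_x(\tau_xA-\langle A\rangle_L)$. Then
\[
\langle\bar A^*\bar A\rangle_L\leq C_AL^{-c}.
\]
\end{corollary}

\begin{proof}
Expand the product and apply~\eqref{eq:cluster} to the pair $A^*,A$.
\end{proof}

\begin{remark}
Let $\mathbf S_x$ be the spin operator at $x$. The N\'eel order parameter corresponds to a component of $\mathbf S_0$ and $w_x=\varepsilon(x)$. For $A=\mathbf S_0\cdot\mathbf S_{e_1}$, the choice $w_x=(-1)^{x_1}$ detects the columnar and plaquette valence bond solids, and $w_x=\varepsilon(x)$ detects the staggered one. Nematic order corresponds to $A=\mathbf S_0\cdot(\mathbf S_{e_1}-\mathbf S_{e_2})$ and $w_x=1$.
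\end{remark}

\subsection*{Absence of exponential decay}
The vectors $|D\rangle$ are not orthogonal, and so it is not obvious that the dimers can be observed through the spins. That they can is the content of the following result of Wildeboer and Seidel~\cite[Sect.~II\,D]{WS}, which rests on a rank computation in exact integer arithmetic.

\begin{lemma}[\cite{WS}]\label{lem:WS}
For every edge $e$ of $\Z^2$ there is a local operator $P_e$, not necessarily self-adjoint, such that $P_e|D\rangle=\one\{e\in D\}|D\rangle$ for all perfect matchings $D$ of every sufficiently large torus.
\end{lemma}

We combine it with an argument of Aizenman, Goldstein and Lebowitz~\cite{AGL}, by which bounded fluctuations of a fractional charge force translation symmetry to break.

\begin{theorem}\label{thm:critical}
There exist self-adjoint $SU(2)$-invariant local observables $A$ and $B$ such that
\[
\sum_{n\geq1}n\,\big|\langle A\,\tau_{(n,n)}B\rangle-\langle A\rangle\langle B\rangle\big|=\infty.
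\]
In particular, this correlation is not $O(n^{-2-\epsilon})$ for any $\epsilon>0$.
\end{theorem}

\begin{proof}
The vectors $|D\rangle$ are $SU(2)$-invariant. After averaging over the group, we can therefore assume that each $P_e$ is invariant too. A local function $f$ of $D$ is a polynomial in the indicators of the edges. The same polynomial in the operators $P_e$ is a local observable $O_f$ with $O_f|D\rangle=f(D)|D\rangle$. Hence, for large $L$,
\[
\langle O_f\,\tau_xO_g\rangle_L=\frac1{Z(\T_L)}\sum_{D,D'}f(D)\,(\tau_xg)(D)\,\langle D'|D\rangle=\bE_0[f\,\tau_xg].
\]
By Theorem~\ref{thm:main}, the law of $D$ under $\bP_0$ converges to a measure $\bP$ on the perfect matchings of $\Z^2$, which is invariant under the symmetries of the lattice and is mixing.

Let $W_n=1/2$ if the vertex $(n,n)$ is matched to its right or lower neighbour, and $W_n=-1/2$ otherwise. By symmetry $\bE W_n=0$. It is enough to show that
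\begin{align}\label{eq:diverge}
\sum_{n\geq1}n\,|\bE[W_0W_n]|=\infty,
\end{align}
because $A$ and $B$ can then be chosen among the real and imaginary parts of $O_{W_0}$.

We first bound the variance of $\Sigma_n=W_0+\cdots+W_{n-1}$. Consider the height function of $D$ on the faces of $\Z^2$, which increases by $\varepsilon(x)(\one\{e\in D\}-\frac14)$ when an edge $e$ is crossed with its endpoint $x$ on the left. Then $\Sigma_{2j}$ is the increment of the height from $(-\frac12,-\frac12)$ to $(2j-\frac12,2j-\frac12)$. Both faces belong to the square lattice $2\Z^2-(\frac12,\frac12)$ of the corners of the cells, and the increment along an edge of this lattice is one of the fluxes $\pm J(u,v)$. So $\Sigma_{2j}$ is the sum of these increments weighted by any finitely supported unit flow between the two faces. Effective resistances in the square lattice grow logarithmically, and hence there is such a flow with energy at most $C\log(j+1)$. Expanding the inequality of Lemma~\ref{lem:GD} with $m=0$ to second order in $f$, and letting $L\to\infty$, gives
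\[
\bE\Big(\sum_uf(u)J(u,u+e)\Big)^2\leq4\sum_uf(u)^2
\]
for finitely supported $f$. Applying this in the two coordinate directions, we get
\begin{align}\label{eq:log}
\bE\,\Sigma_{2j}^2\leq C\log(j+1).
\end{align}

Suppose that~\eqref{eq:diverge} fails. Then
\[
\bE\,\Sigma_n^2=\sum_{|i|<n}(n-|i|)\,\bE[W_0W_i]=n\sum_{i\in\Z}\bE[W_0W_i]+O(1).
\]
By~\eqref{eq:log} the last series vanishes, and so $\Sigma_n$ is bounded in $L^2(\bP)$. Let $\tau$ be the diagonal shift, so that $W_n=W_0\circ\tau^n$. The averages $\phi_N=(\Sigma_1+\cdots+\Sigma_N)/N$ are bounded in $L^2(\bP)$, and they satisfy
\[
\phi_N-\phi_N\circ\tau=W_0-\tfrac1N\,\Sigma_N\circ\tau .
\]
Any weak limit point $\phi$ is thus a real random variable with $\phi-\phi\circ\tau=W_0\in\{\pm\frac12\}$. It follows that $e^{2\pi\mathrm i\phi}$ is an eigenfunction of $\tau$ with eigenvalue $-1$. This contradicts the mixing of $\bP$.
\end{proof}

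\begin{remark}
By the exponential clustering theorem~\cite{HK,NS}, Theorem~\ref{thm:critical} implies that $\langle\cdot\rangle$ is not a nondegenerate gapped ground state of any Hamiltonian with bounded finite-range interactions.
\end{remark}

\end{document}
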